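\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\bX}{\mathbf X}
\newcommand{\bY}{\mathbf Y}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Pow}{\mathrm{Pow}}
\newcommand{\SNR}{\mathrm{SNR}}

\title{The power envelope for conditional independence testing\\ and the optimality of local permutations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how much power a test of conditional independence between $X$ and $Y$ given $Z\in[0,1]^d$ can have. The variables $X$ and $Y$ are arbitrary. Type I error must be controlled, given the observed confounders, over all nulls whose two conditional marginals are H\"older in total variation, with exponents $s_X,s_Y>0$. Whenever $d\ne2(s_X+s_Y)$, we compute the local maximin power over all valid tests exactly, and we attain it with a local permutation test that is valid in finite samples. Below the critical dimension, the envelope is the power of the Neyman--Pearson oracle. Above it, the optimal bins have size two: a test that swaps a vanishing fraction of the data in very close pairs is asymptotically optimal, constant included. The envelope is then given by a Huber-type robust information and, for smoothness above one, by the error of recovering a derivative from a Poisson point process. At the critical dimension we show that the rate is $n^{-1/2}$ but that oracle power is out of reach.
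\end{abstract}

\section{Introduction}

We consider the problem of testing conditional independence (CI). Given i.i.d.\ triples $(X_i,Y_i,Z_i)$, $i\in[n]$, with a continuous confounder $Z$, the null hypothesis is
\[
H_0:\quad X\perp\!\!\!\perp Y\mid Z .
\]
The first questions that Neyman--Pearson theory asks of a testing problem are how large the power of a valid test can be, and which test achieves it. We answer both for nonparametric smoothness nulls.

\subsection{Hardness, smoothness and local permutations}

If the null is unrestricted, no valid test has power above its level \cite{SP}, and even pointwise asymptotic validity excludes consistency \cite{Suth}. A standard remedy is to require that the laws of $X$ and of $Y$ given $Z=z$ vary smoothly in $z$. The local permutation test (LPT) of Kim et al.\ \cite{Kim} exploits this by permuting $X$ within bins of nearby $Z$ values.

Chen, Hore and Barber \cite{CHB} let the bins depend on the observed confounders, and bound the Type I error conditionally on them. They compare the LPT with an oracle that knows the null distribution exactly. In a Gaussian linear confounder model, they find that bins of size $m$ keep a fraction $\sqrt{(m-1)/m}$ of the oracle's signal-to-noise ratio, and they ask how far such oracle performance extends. Three issues remain.
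\begin{itemize}
\item The oracle does not have to be valid over the whole null, so it may be the wrong benchmark.
\item It is not known which bins and statistics are best, or whether a test of another kind could beat every LPT.
\item When all points are binned under Lipschitz smoothness, the guarantees of \cite{CHB} give asymptotic validity only for $d\le3$. Whether higher smoothness helps was asked in \cite{Kim}.
\end{itemize}

\subsection{Earlier work on optimal power}

Exact optimality results for CI testing are available when the law of $X$ given $Z$ is known \cite{KR}, or when the nuisance functions can be estimated well enough for root-$n$ inference \cite{Niu}. Outside these settings the literature gives rates. Minimax separation rates for confounders of low dimension are in \cite{NBW,Kim}.

The closest results concern the related problem of estimating a constant conditional variance with an $s$-H\"older mean, for $d>4s$. When $s\le1$, differencing close pairs gives the optimal rate $n^{-4s/(d+4s)}$ \cite{R08,Shen,AL}. When $s>1$, Dobriban et al.\ \cite{DMRW} and Aronow and Lopatto \cite{AL} recently obtained the rate $n^{-2(s+1)/(d+4)}$ by correcting each close pair with its neighbors, and \cite{AL} gives a lower bound within a factor $e^{C\sqrt{\log n}}$. Those lower bounds are unconditional, so they neither imply ours nor follow from them. Our rate agrees with theirs when $s_X=s_Y$. What is new here is the exact limit of the power, and a test that attains it. We know of no earlier result of this kind for CI testing below the root-$n$ threshold.

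We borrow several ideas. Corrected close pairs come from \cite{DMRW,AL}. Priors in which rough nuisance functions imitate the signal go back to \cite{WBCL,R09}. Calibration by worst-case conditional bias, and its link to optimal recovery, follow \cite{Don,AK}. The product form of the bias in a matched pair appears in \cite{GKR,CHB}. Our optimal score is an analogue of Huber's censored likelihood ratio \cite{Huber}, and the optimality of swaps parallels the efficiency of conditional scores in mixture models \cite{Lind}.

\subsection{Our contributions}

Let $s_X,s_Y>0$ be the two smoothness exponents, and put
\[
\bar s=s_X+s_Y,\qquad \beta=(s_X\wedge1)+(s_Y\wedge1).
\]
\begin{itemize}
\item We add an explicit margin to the LPT that makes it valid in finite samples, for every design, dimension and smoothness (Theorem~\ref{thm:valid}).
\item For $d<2\bar s$, the LPT attains oracle power in every direction of dependence (Theorem~\ref{thm:low}). For $d\ge2\bar s$, no valid test does (Theorem~\ref{thm:crit}). This answers the question of \cite{CHB} for H\"older classes.
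\item Our main result, Theorem~\ref{thm:main}, gives the exact power envelope for $d>2\bar s$ and shows that an LPT with bins of size two attains it.
\end{itemize}

\begin{center}
\begin{tabular}{llll}
\toprule
Regime & Detectable dependence $\theta_n$ & Envelope & Optimal bins\\
\midrule
$d<2\bar s$ & $n^{-1/2}$ & oracle power & large\\
$d=2\bar s$ & $n^{-1/2}$ & strictly below the oracle & not determined\\
$d>2\bar s$ & $n^{-(\bar s+\beta)/(d+2\beta)}$ & formula \eqref{eq:star} & $o(n)$ close pairs\\
\bottomrule
\end{tabular}
\end{center}

\paragraph{Organization of the paper.} Section~\ref{sec:method} defines the tests, Section~\ref{sec:valid} treats their validity, and Section~\ref{sec:power} their power. All proofs are in the appendices.

\section{Methodology}\label{sec:method}

The variables $X$ and $Y$ take values in standard Borel spaces. The confounder has a bounded density $g$ supported on $[0,1]^d$. We assume nothing else about $g$, and our tests do not use it. We write $\bX,\bY,\bZ$ for the data vectors, $\ell=n^{-1/d}$ for the typical spacing of the design, and $\theta=\theta_n$ for the rate in the table. The ball of radius $M$ at the origin is $\B_M$.

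A model is a kernel $P=(P_z)_{z\in\R^d}$ giving the law of $(X,Y)$ given $Z=z$. It has marginals $P^X_z,P^Y_z$ and \emph{covariance measure} $C^P_z=P_z-P^X_z\otimes P^Y_z$. For a signed measure, $\|\mu\|=\sup_A|\mu(A)|$. For $s>0$, let $r=\lceil s\rceil-1$ and
\[
|f|_s=\sup_{z\ne z'}\frac{\|D^rf(z)-D^rf(z')\|}{|z-z'|^{s-r}},
\]
using Euclidean operator norms.

\begin{definition}
The class $\cP$ consists of the kernels with $|z\mapsto P^X_z(A)|_{s_X}\le L_X$ and $|z\mapsto P^Y_z(A')|_{s_Y}\le L_Y$ for all measurable $A,A'$. The null is $\cP_0=\{P\in\cP:C^P\equiv0\}$. A test $\phi$ is \emph{valid} if $\E_P[\phi\mid\bZ=\mathbf z]\le\alpha$ for all $P\in\cP_0$ and all $\mathbf z$.
\end{definition}

For $s_X=s_Y=1$ these are the total variation Lipschitz class and the conditional notion of validity used in \cite{CHB}.

We identify a vector $\lambda$ with the measure $\sum_i\lambda_i\delta_{Z_i}$, and put $|\lambda|^*_s=\sup\{\lambda(f):|f|_s\le1\}$. For a bounded function $\psi(x,y)$, let
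\[
\osc(\psi)=\sup_{x,x',y,y'}|\psi(x,y)-\psi(x',y)-\psi(x,y')+\psi(x',y')|.
\]
A signed measure $\mu$ of total mass zero is $\|\mu\|$ times a difference of two probability measures. Hence, for $P\in\cP$ and vectors $\lambda,\lambda'$ that sum to zero,
\begin{equation}\label{eq:bias}
\Big|\sum_{i,j}\lambda_i\lambda'_j\,(P^X_{Z_i}\otimes P^Y_{Z_j})(\psi)\Big|\le L_XL_Y\,|\lambda|^*_{s_X}|\lambda'|^*_{s_Y}\osc(\psi).
\end{equation}

\subsection{Local permutation tests with a margin}

The test has three ingredients, all chosen from $\bZ$ alone.

\paragraph{(i) Bins.} Choose disjoint neighborhoods $N_1,\dots,N_K\subseteq[n]$ and bins $B_k\subseteq N_k$ of sizes $m_k\ge2$. Let $\Pi$ be the group of permutations acting within the bins, and let $z_k$ be one design point of $B_k$.

\paragraph{(ii) A statistic.} Choose bounded scores $\psi_k$, and matrices $A_k=\sum_l\lambda_{kl}\lambda_{kl}'^\top$ on $N_k\times N_k$ built from vectors that sum to zero. Let $A^0_k$ be the centering matrix $I-\mathbf 1\mathbf 1^\top/m_k$ of $B_k$, padded with zeros. Define
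\[
T=\sum_k\sum_{i,j\in N_k}(A_k)_{ij}\,\psi_k(X_i,Y_j),\qquad
T^0=\sum_k\sum_{i,j\in B_k}(A^0_k)_{ij}\,\psi_k(X_i,Y_j).
\]
Here $T^0$ is an ordinary within-bin covariance statistic. The difference $G_k=A_k-A_k^0$ removes polynomial trends. It will be zero when $s_X,s_Y\le1$.

\paragraph{(iii) A margin.} Let $\delta_k$ be the supremum of $\|P^X_{Z_i}-P^X_{Z_j}\|$ and $\|P^Y_{Z_i}-P^Y_{Z_j}\|$ over $i,j\in N_k$ and $P\in\cP$. A bounded function with bounded H\"older seminorm is uniformly continuous, so $\delta_k$ tends to zero with the diameter of the neighborhood. With entrywise matrix norms, set
\[
b_k=L_XL_Y\osc(\psi_k)\sum_l|\lambda_{kl}|^*_{s_X}|\lambda'_{kl}|^*_{s_Y},\qquad
v_k=\osc(\psi_k)^2\big(8\|G_k\|_2^2+4\delta_k\|G_k\|_1^2+2\delta_km_k^3\big).
\]

\paragraph{The p-value.} For a small $\alpha_0>0$, let $\mathsf m=\sum_kb_k+(\sum_kv_k/\alpha_0)^{1/2}$ and
\begin{equation}\label{eq:p}
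p=\alpha_0+\frac1{|\Pi|}\sum_{\sigma\in\Pi}\mathbf 1\big\{T^0(\bX_\sigma,\bY)\ge T(\bX,\bY)-\mathsf m\big\}.
\end{equation}

\subsection{Two examples}

\subsubsection{Example: large bins}
Cut $[0,1]^d$ into cubes of side $\ell\log n$. Group the points of each cube into bins of size $m$, and discard the remainder. Take $N_k=B_k$ and $A_k=I-H_k$, where $H_k$ projects onto the polynomials of degree less than $s_X\vee s_Y$, evaluated on the bin. Decompose $A_k$ along an orthonormal basis of its range.

\subsubsection{Example: close pairs}
Suppose $d>2\bar s$, and define $\tau=n^{-(d-2\bar s)/(d(d+2\beta))}$. Then
\begin{equation}\label{eq:tau}
\theta=\ell^{\bar s}\tau^\beta,\qquad n\tau^d\theta^2=1 .
\end{equation}
Fix constants $\Lambda,M\ge1$. A pair $i<j$ is \emph{close} if $|Z_i-Z_j|\le\Lambda\tau\ell$. A close pair is \emph{good} if no third point lies within $\ell/\log n$ of $Z_i$, and no member of another close pair lies within $\ell\log^3n$ of $Z_i$.

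The bins are the good pairs. For $B_k=\{i,j\}$, put $z_k=Z_i$ and $w_k=(Z_j-Z_i)/(\tau\ell)$. Let $N_k$ index the points within $M\ell$ of $Z_i$, and let $\xi_k=\{(Z_l-Z_i)/\ell:l\in N_k\setminus B_k\}$.

For $s>1$, we predict the increment across the pair from the neighbors as well as possible:
\[
\overline e_s(w,\xi)=\min\Big\{|\delta_w-\delta_0-\hat\lambda|^*_s:\ \hat\lambda\text{ supported on }\{0\}\cup\xi,\ \|\hat\lambda\|_1\le M|w|\Big\}.
\]
For $s\le1$, take $\hat\lambda=0$ and $\overline e_s(w,\xi)=|w|^s$. Let $\lambda^X_k$ and $\lambda^Y_k$ be the coefficient vectors of $\delta_w-\delta_0-\hat\lambda$ at $(\tau w_k,\xi_k)$, for $s=s_X$ and $s=s_Y$. Put $A_k=\frac12\lambda^X_k\lambda_k^{Y\top}$. Then
\begin{equation}\label{eq:uk}
b_k=\tfrac12\theta u_k\osc(\psi_k),\qquad u_k=L_XL_Y\tau^{-\beta}\,\overline e_{s_X}(\tau w_k,\xi_k)\,\overline e_{s_Y}(\tau w_k,\xi_k).
\end{equation}
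Pairs with $u_k=\infty$ are dropped.

\section{Validity}\label{sec:valid}

\begin{theorem}\label{thm:valid}
For every $n$, every choice of the ingredients and every $P\in\cP_0$, the p-value \eqref{eq:p} satisfies $\mathbb P(p\le\alpha\mid\bZ)\le\alpha$ for all $\alpha\in(0,1)$.
\end{theorem}

There is no excess Type I error and no restriction on the dimension. The price is the margin. We show next that it is the unavoidable price, since tests that pay it are optimal.

\section{Power}\label{sec:power}

\subsection{Local alternatives and the oracle}

Fix $\alpha\in(0,1)$, a reference null $P^0\in\cP_0$, and a \emph{direction} $C=(C_z)_{z\in[0,1]^d}$. Each $C_z$ is a signed measure with zero marginals and with density $h_z$ relative to $P^0_z$. Let $\|\psi\|_z$ be the $L^2(P^0_z)$ distance from $\psi$ to the additive functions $a(x)+b(y)$. We assume that $z\mapsto C_z$ is continuous in $\|\cdot\|$, that $\sup_z\|h_z\|_z<\infty$, and that
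\[
\SNR_{\rm ORC}^2:=\E\|h_Z\|_Z^2>0 .
\]
This is the squared signal-to-noise ratio of the oracle that tests $P^0$ against $P^0+n^{-1/2}C$.

Let $\cA(\theta,\eta)$ be the set of $P\in\cP$ such that, for all $z\in[0,1]^d$,
\[
\|P^X_z-P^{0,X}_z\|\le\eta,\qquad\|P^Y_z-P^{0,Y}_z\|\le\eta,\qquad\|C^P_z-\theta C_z\|\le\eta\theta,
\]
and let $\Pow_\eta(\phi)=\inf_{P\in\cA(\theta,\eta)}\E_P[\phi\mid\bZ]$. As in classical local minimax theory, the arbitrarily small neighborhood prevents a test from profiting from exact knowledge of the nuisance.

\begin{definition}\label{def:env}
The \emph{envelope has signal-to-noise ratio $S$}, and is \emph{attained} by a family of valid tests, if both of the following hold.
\begin{enumerate}
\item[(a)] For all valid tests $\phi_n$ and all $\eta>0$, $\Pow_\eta(\phi_n)\le\Phi(\Phi^{-1}(\alpha)+S)+o_P(1)$.
\item[(b)] For each $\epsilon>0$ there are $\eta>0$ and tests $\phi_n$ in the family such that $\Pow_\eta(\phi_n)\ge\Phi(\Phi^{-1}(\alpha)+S)-\epsilon$ with probability tending to one.
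\end{enumerate}
\end{definition}

In (b) the scores may be tuned to $(P^0,C)$, as for any point-optimal test. Validity holds whether or not this tuning is right.

\subsection{When oracle power is attainable}

\begin{theorem}\label{thm:low}
If $d<2\bar s$, the envelope has signal-to-noise ratio $\SNR_{\rm ORC}$ and is attained by large-bin tests. If also $s_X,s_Y\le1$, then bins of any fixed size $m\ge2$ satisfy (b) with $S=\sqrt{(m-1)/m}\;\SNR_{\rm ORC}$.
\end{theorem}

So the efficiency factor that \cite{CHB} found in the Gaussian model is achievable in every direction. The condition on the dimension cannot be relaxed.

\begin{theorem}\label{thm:crit}
Suppose that $P^0$ satisfies the H\"older bounds with constants strictly smaller than $L_X,L_Y$.
\begin{enumerate}
\item[(i)] If $d=2\bar s$, then (a) holds with some $S<\SNR_{\rm ORC}$. For any $\epsilon>0$ and all large $t$, a large-bin test with cubes of side $O(\ell)$ has $\Pow_\eta\ge1-\epsilon$ in the direction $tC$, for some $\eta>0$ and with probability tending to one.
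\item[(ii)] If $d>2\bar s$ and $\theta_n'=o(\theta_n)$, for example $\theta'_n=n^{-1/2}$, then every valid test has worst-case power at most $\alpha+o_P(1)$ over $\cA(\theta'_n,\eta)$.
\end{enumerate}
If $X$ and $Y$ take finitely many values and $P^0$ is strictly positive, both upper bounds hold even at the single alternative $P^0+\theta_nC$, respectively $P^0+\theta_n'C$.
\end{theorem}

\subsection{The envelope in high dimension}

Two quantities determine the envelope. The first is the information that survives confounding of size $u\ge0$:
\begin{equation}\label{eq:Delta}
\Delta_z(u)=\sup_{\psi\text{ bounded}}\big\{2C_z(\psi)-2u\osc(\psi)-\|\psi\|_z^2\big\}.
\end{equation}
It decreases from $\Delta_z(0)=\|h_z\|_z^2$. It vanishes for $u\ge2\|C_z\|$, because $C_z(\psi)\le2\|C_z\|\osc(\psi)$. A near-maximizer is a version of the score $h_z$ with censored oscillation.

The second measures how well the neighbors of a close pair reveal the local trend. For a unit vector $\mathbf u$ and a point set $\cN$, let $\cE_s(\mathbf u,\cN)=1$ if $s\le1$, and
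\[
\cE_s(\mathbf u,\cN)=\sup\big\{\partial_{\mathbf u}f(0):\ |f|_s\le1,\ f=0\text{ on }\{0\}\cup\cN\big\}\qquad\text{if }s>1 .
\]
Put $\cE(\mathbf u,\cN)=\cE_{s_X}(\mathbf u,\cN)\,\cE_{s_Y}(\mathbf u,\cN)$. We write $\cE$ for its value when $\cN$ is a Poisson process of unit intensity on $\R^d$. The law of $\cE$ does not depend on $\mathbf u$.

\begin{theorem}\label{thm:main}
If $d>2\bar s$, the envelope at the rate $\theta_n=n^{-(\bar s+\beta)/(d+2\beta)}$ is attained by close-pair tests. Its signal-to-noise ratio $\SNR_\star\in(0,\infty)$ is given by
\begin{equation}\label{eq:star}
\SNR_\star^2=\frac{\E\big[\cE^{-d/\beta}\big]}{2\,(L_XL_Y)^{d/\beta}}\int_{[0,1]^d}g(z)^{1+\bar s/\beta}\int_{\R^d}\Delta_z(|w|^\beta)\,dw\,dz .
\end{equation}
\end{theorem}

\subsubsection{Implications for bin size}
The optimal bin size jumps from infinity to two as $d$ crosses $2\bar s$. Above the threshold, neither larger bins nor tests of any other kind improve on pairs. The optimal test swaps only $O(\theta_n^{-2})=o(n)$ pairs, and should give pair $k$ a near-maximizer of \eqref{eq:Delta} at $(z_k,u_k)$. Smoothness beyond Lipschitz does help, but only through a correction to the observed statistic and a smaller margin. The permutations themselves are still swaps.

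\subsubsection{A proof sketch of Theorem~\ref{thm:main}}
The main task is the upper bound on power. We randomize the marginals under the null and under the alternative so that the two mixtures are as close as the smoothness allows.

At almost every design point there is room for a bump that vanishes at all other design points. Correlated bumps in the two marginals then imitate the dependence exactly, which \emph{erases} that observation. We show that nearly all the points that cannot be erased belong to good pairs.

Within a pair, the two members can be moved together freely, but their difference is limited by smoothness. We choose both movements so that the likelihood ratio of the mixtures is, to first order, the swap statistic with the optimal score. Summing over pairs gives \eqref{eq:star}.

\subsection{Special case: binary treatment and outcome}

In this case the optimal test is explicit, needs no reference null, and is globally maximin.

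\begin{corollary}\label{cor:bin}
Let $X,Y\in\{0,1\}$, $s_X=s_Y=1$, $L_X=L_Y=L$ and $d\ge5$, so that $\theta_n=n^{-4/(d+4)}$. Fix $t>0$. The alternatives are all $P\in\cP$ with $\mathrm{Cov}(X,Y\mid Z=z)\ge t\theta_n$ on $[0,1]^d$. Then the conditional maximin power over valid tests converges in probability to $\Phi(\Phi^{-1}(\alpha)+S)$, where
\[
S^2=\frac{64\,\mathrm{vol}(\B_1)\;t^{2+d/2}}{(d+2)(d+4)\,L^d}\int g^2 .
\]
It is attained by the close-pair test with $\Lambda\ge\sqrt t/L$, $\alpha_0=1/\log n$ and
\[
T=\frac12\sum_{\text{good pairs}}\Big(t-\frac{L^2|Z_i-Z_j|^2}{\theta_n}\Big)_+(X_i-X_j)(Y_i-Y_j).
\]
\end{corollary}

\section{Conclusion}

Away from one critical dimension, local permutation tests are asymptotically optimal among all conditionally valid tests of a smooth CI null. They match the oracle in low dimension, and in high dimension they extract all the usable information from the closest pairs.

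We leave three questions open. The first is the exact envelope at $d=2\bar s$, which includes the Lipschitz case $d=4$. The second is the envelope for tests that are valid only on average over $\bZ$, which may be higher than ours. The third is whether the optimal scores can be learned from the data without loss.

\appendix

\section{Proof of Theorem~\ref{thm:valid}}

Condition on $\bZ$, and let $T_k,T^0_k$ be the $k$th summands of $T,T^0$.

\paragraph{Step 1: the correction has small variance.} We claim that for every $P\in\cP$,
\begin{equation}\label{eq:var}
\Var(T_k-T_k^0)\le\osc(\psi_k)^2\big(4\|G_k\|_2^2+2\delta_k\|G_k\|_1^2\big).
\end{equation}
The rows and columns of $G_k$ sum to zero. So we may replace $\psi_k$ by its version $\bar\psi$ that is doubly centered under $P^X_{z_k}\otimes P^Y_{z_k}$. Then $|\bar\psi|\le\osc(\psi_k)$, and integrating one argument of $\bar\psi$ against a marginal at any point of $N_k$ gives at most $\delta_k\osc(\psi_k)$ in absolute value.

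The diagonal terms are independent, so their sum has variance at most $\osc(\psi_k)^2\sum_i(G_k)_{ii}^2$. Now expand the second moment of the off-diagonal sum. Products of two terms with the same index set contribute at most $2\osc(\psi_k)^2\sum_{i\ne j}(G_k)_{ij}^2$. In every other product some index appears only once, so these contribute at most $\delta_k\osc(\psi_k)^2\|G_k\|_1^2$. Adding the two parts, at the cost of a factor two, gives \eqref{eq:var}.

\paragraph{Step 2: coupling with exchangeable data.} Let $P\in\cP_0$. Let $\rho$ be the density of the law of $\bX_{B_k}$ relative to its symmetrization. Keep $\bX_{B_k}=\mathbf x$ with probability $1\wedge\rho(\mathbf x)^{-1}$. Otherwise replace it by a rearrangement $\mathbf x_\sigma$, chosen with probability proportional to $(1-\rho(\mathbf x_\sigma))_+$. Since $\rho$ averages to one over rearrangements, the result has the symmetrized law. It differs from $\mathbf x$ with probability equal to the total variation distance between the two laws, which is at most $m_k\delta_k$.

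Do this independently in each bin to obtain $\bX^*$, and let $T_k^*=T^0_k(\bX^*,\bY)$. The vector $\bX^*$ is $\Pi$-invariant in law and independent of $\bY$. Hence $\E T_k^*=0$, and the ordinary permutation p-value $p^*$ of $\sum_kT^*_k$ is valid. The permutation distribution of $T^0$ is the same for $\bX^*$ as for $\bX$.

\paragraph{Step 3: conclusion.} We have $|T^0_k|\le m_k\osc(\psi_k)/2$, so $\E(T^0_k-T_k^*)^2\le m_k^3\delta_k\osc(\psi_k)^2$. The variables $T_k-T_k^*$ are therefore independent with variance at most $v_k$. By \eqref{eq:bias} their means are at most $b_k$. Chebyshev's inequality gives $T-\mathsf m\le\sum_kT^*_k$ with probability at least $1-\alpha_0$, and on this event $p\ge\alpha_0+p^*$. For $\alpha\ge\alpha_0$ the rejection probability is thus at most $\alpha_0+(\alpha-\alpha_0)$. For $\alpha<\alpha_0$ it is zero. \qed

\section{Proofs from Section~\ref{sec:power}: attaining the envelope}\label{app:ach}

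\subsection{A general power bound}

Consider tests whose bins have a fixed size $m$, whose neighborhoods have diameter $o(1)$, whose scores come from a fixed finite set $\Psi$, and for which $\sum_i|(A_k)_{ii}|\le2m$. Let $\alpha_0<\alpha$, and define
\[
U=\theta\sum_k\big\{\theta\operatorname{tr}(A_k)C_{z_k}(\psi_k)-2b_k\big\},\quad
V=(m-1)\theta^2\sum_k\|\psi_k\|_{z_k}^2,\quad
W=\theta^2\sum_kv_k .
\]

\begin{lemma}\label{lem:pow}
For any $c,\epsilon>0$ there is $\eta>0$ such that, for large $n$, on the event $\{K\theta^2\le c,\ V\ge1/c\}$,
\[
\Pow_\eta\ge\Phi\Big(\Phi^{-1}(\alpha-\alpha_0)+\frac{U-2\sqrt{W/\alpha_0}}{\sqrt V}\Big)-\alpha_0-\epsilon .
\]
\end{lemma}

\begin{proof}
All estimates are uniform over $P\in\cA(\theta,\eta)$. We have
\[
\E T_k=\sum_{i,j}(A_k)_{ij}(P^X_{Z_i}\otimes P^Y_{Z_j})(\psi_k)+\sum_i(A_k)_{ii}\,C^P_{Z_i}(\psi_k).
\]
By \eqref{eq:bias} and the continuity of $C$, it follows that $\theta(\E T-\sum_kb_k)\ge U-O(\eta)-o(1)$. By \eqref{eq:var} and Chebyshev's inequality, with probability at least $1-\alpha_0$,
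\[
\theta(T-\mathsf m)\ge\theta(T^0-\E T^0)+U-2\sqrt{W/\alpha_0}-O(\eta)-o(1).
\]
The law of bin $k$ is within total variation $O(\eta)+o(1)$ of $(P^0_{z_k})^{\otimes m}$. Under that law, $T^0_k$ and its permuted copies have mean zero and variance $(m-1)\|\psi_k\|^2_{z_k}$. So the variance of $\theta T^0$ and the mean of its permutation variance both equal $V+O(\eta)+o(1)$.

The permutation variance is $\theta^2$ times a sum of $K$ independent bounded terms, so it concentrates at its mean. Both the sampling law and the permutation law of $\theta T^0$ are laws of sums of independent terms of size $O(\theta)$. Applying the Berry--Esseen theorem to each gives the claim.
\end{proof}

\paragraph{Choice of scores.} For a finite set $\Psi\ni0$, let $\Delta^\Psi$ be \eqref{eq:Delta} with the supremum restricted to $\Psi$. Each function in that supremum is continuous in $(z,u)$. So by the Lindel\"of property, $\Delta^\Psi\uparrow\Delta$ pointwise along some increasing sequence of finite sets.

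Let $\psi_k$ attain $\Delta^\Psi_{z_k}(u_k)$, where $u_k=0$ for large bins. Put
\[
\mathsf u=\theta^2\sum_k\big\{C_{z_k}(\psi_k)-u_k\osc(\psi_k)\big\},\qquad\mathsf v=\theta^2\sum_k\|\psi_k\|^2_{z_k}.
\]
Since $(\mathsf u-\mathsf v)^2\ge0$,
\begin{equation}\label{eq:uv}
\mathsf u^2/\mathsf v\ \ge\ 2\mathsf u-\mathsf v\ =\ \theta^2\sum_k\Delta^\Psi_{z_k}(u_k).
\end{equation}
By Cauchy--Schwarz, $\mathsf u^2\le K\theta^2\,\mathsf v\sup_z\|h_z\|_z^2$. So $\mathsf v$ is bounded away from zero whenever the right side of \eqref{eq:uv} is.

\subsection{Large bins}

Let $d<2\bar s$, and let $d_0$ be the dimension of the space of polynomials of degree less than $s_X\vee s_Y$. Only $o(n)$ points are discarded. Hence $K\theta^2\to1/m$, and the right side of \eqref{eq:uv} converges to $\E\Delta^\Psi_Z(0)/m$.

By Taylor's theorem, a unit vector $\lambda$ in the range of $A_k$ has $|\lambda|_s^*=O((\ell\log n)^s)$ for $s=s_X,s_Y$. So $\theta\sum_kb_k=O(n^{1/2-\bar s/d}\log^{\bar s}n)\to0$. Also $\operatorname{tr}A_k\ge m-d_0$, $\|G_k\|_2^2\le d_0-1$ and $C_{z_k}(\psi_k)\ge0$. Therefore
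\[
\frac U{\sqrt V}\ge\frac{m-d_0}{\sqrt{m(m-1)}}\big(\E\Delta_Z^\Psi(0)\big)^{1/2}-o_P(1),\qquad W\le\frac{c_\Psi(d_0-1)}m+o_P(1),
\]
and $V$ is bounded below uniformly in $m$. Choose $\Psi$ large, then $\alpha_0$ small, then $m$ large. Lemma~\ref{lem:pow} gives (b) in Theorem~\ref{thm:low}. If $s_X,s_Y\le1$ then $d_0=1$, which gives the statement for fixed $m$.

If $d=2\bar s$, fix $m>d_0$ and use cubes of side $M\ell$. For large $M$ the discarded fraction is small, so $\mathsf u$ stays bounded below. Now $\theta\sum_kb_k=O(1)$. Keep the same scores and replace $C$ by $tC$. Then $U\ge ct-c'$ for constants $c,c'>0$, while $V$ and $W$ do not change. This proves the second claim of Theorem~\ref{thm:crit}(i).

\subsection{Close pairs}

Let $d>2\bar s$. Here $\|G_k\|_1=O(\tau)$, $\operatorname{tr}A_k=1+O(\tau)$ and $\delta_k\to0$. By Lemma~\ref{lem:lln}, $K\theta^2$ converges in probability to a constant. So by \eqref{eq:uk}, $U=\mathsf u+o_P(1)$, $V=\mathsf v$ and $W=o_P(1)$.

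Let $\cN_a$ be a Poisson process of intensity $a$. Rescaling shows that $\cE(\mathbf u,\cN_a)$ has the law of $a^{-(\bar s-\beta)/d}\cE$. A change of variables in $w$ then gives, for $c>0$,
\begin{equation}\label{eq:scale}
\frac12\int g(z)^2\int_{\R^d}\E\,\Delta_z\Big(cL_XL_Y|w|^\beta\,\cE\big(w/|w|,\cN_{g(z)}\big)\Big)\,dw\,dz=c^{-d/\beta}\,\SNR_\star^2 .
\end{equation}
Apply Lemma~\ref{lem:lln} to the right side of \eqref{eq:uv}. The function $\Delta^\Psi_z$ is continuous and nonincreasing, so we may use the first inequality of Lemma~\ref{lem:rec} and Fatou's lemma. Let $n\to\infty$, then $M\to\infty$, and then let $\Lambda$ and $\Psi$ increase. By \eqref{eq:scale}, the right side of \eqref{eq:uv} can be made to exceed any number below $\SNR_\star^2$, with probability tending to one. Lemma~\ref{lem:pow} with small $\alpha_0$ gives (b) in Theorem~\ref{thm:main}. This argument also applies if $\SNR_\star=\infty$, a case that we exclude below.

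\section{Proofs from Section~\ref{sec:power}: no valid test does better}\label{app:conv}

Condition on $\bZ$. We construct priors on $\cP_0$ and on $\cA(\theta,\eta)$ whose mixtures factor over blocks of observations. The block likelihood ratios will be $1+\zeta_k$ with $\max_k\|\zeta_k\|_\infty\to0$. Let $\sigma_n^2=\sum_k\E_0\zeta_k^2$ be the total $\chi^2$ divergence. When $\sigma_n$ is bounded, a Taylor expansion and the central limit theorem show that the log-likelihood ratio is asymptotically $N(\mp\sigma_n^2/2,\sigma_n^2)$ under the two mixtures. The Neyman--Pearson lemma then gives, for every valid test,
\begin{equation}\label{eq:NP}
\Pow_\eta(\phi_n)\le\Phi(\Phi^{-1}(\alpha)+\sigma_n)+o(1).
\end{equation}

\subsection{Reduction to finitely many values}

Fix $\eta$ and $0<\gamma\le\min(\eta/4,1/2)$. On the cube, the marginals of $P^0$ are continuous in total variation. So they are dominated by probability measures $\pi^X,\pi^Y$. Their densities, and those of the $C_z$, form compact subsets of the corresponding $L^1$ spaces. Conditional expectations along a generating sequence of partitions converge uniformly on compact sets.

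Hence there are finite partitions of the two sample spaces with the following property. Replacing each of these measures by the one with the same cell masses, spread within cells according to $\pi^X$, $\pi^Y$ or $\pi^X\otimes\pi^Y$, changes it by at most $\eta/4$. We identify such measures with their vectors of cell masses.

Let $C'_z$ be the matrix of cell masses of $C_z$. Let $q^X_z$ be $1-\gamma$ times the cell masses of $P_z^{0,X}$, plus $\gamma$ times the uniform vector. Define $q^Y_z$ in the same way. These vectors are bounded below, and they satisfy the H\"older bounds with constants $(1-\gamma)L_X$ and $(1-\gamma)L_Y$.

Let $\Delta'_z$ be \eqref{eq:Delta} for this finite model. Since $q^X_z\otimes q^Y_z$ is at least $(1-\gamma)^2$ times the cell masses of $P^0_z$, rescaling $\psi$ gives
\begin{equation}\label{eq:comp}
\Delta'_z(u)\le(1-\gamma)^{-2}\Delta_z(u).
\end{equation}
Let $\cK$ be the convex hull of the matrices $(\delta_x-\delta_{x'})\otimes(\delta_y-\delta_{y'})$. Its support function is $\osc$. The minimax theorem gives
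\begin{equation}\label{eq:dual}
\Delta'_z(u)=\min_{\Gamma\in\cK}\sum_{x,y}\frac{(C'_z-u\Gamma)(x,y)^2}{q^X_z(x)\,q^Y_z(y)} .
\end{equation}
Also $C'_z\in c_0\cK$, where $c_0=2\sup_z\|C_z\|$. Every $\Gamma\in\cK$ equals $\E[\mu^X\otimes\mu^Y]$ for a random pair of zero-sum vectors with $\|\mu^X\|,\|\mu^Y\|\le1$ whose law is invariant under a joint change of sign. We say that the pair \emph{represents} $\Gamma$.

Our priors take the form
\begin{equation}\label{eq:prior}
\text{null: }(\tilde q^X+a^X)\otimes(\tilde q^Y+a^Y),\qquad
\text{alternative: }(\tilde q^X+a^X)\otimes(\tilde q^Y-a^Y)+\theta C',
\end{equation}
with $C'=0$ off the cube. Here $\tilde q=q+o(1)$ is deterministic, and $a^X,a^Y$ are random zero-sum perturbations that are uniformly $o(1)$. If the H\"older bounds hold, then for large $n$ these kernels lie in $\cP_0$ and $\cA(\theta,\eta)$.

An unperturbed observation contributes $\theta^2(\Delta'_{Z_i}(0)+o(1))$ to $\sigma_n^2$. So taking $a=0$ and letting $\gamma\to0$ proves (a) in Theorem~\ref{thm:low}.

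We will use one elementary fact repeatedly. If $f$ is supported in a ball of radius $\rho$, then
\begin{equation}\label{eq:supp}
\|D^jf\|_\infty\le c\,|f|_s\,\rho^{s-j},\qquad0\le j\le r .
\end{equation}

\subsection{Erasing single observations}\label{app:erase}

Let $\varphi_i^X,\varphi_i^Y$ equal one at $Z_i$ and vanish at all other design points. Suppose they are supported in open balls of radius $O(\ell)$, and that no point lies in more than $\varpi$ of these balls. Put $\kappa^X_i=|\varphi^X_i|_{s_X}$ and $\kappa^Y_i=|\varphi^Y_i|_{s_Y}$, and fix $\epsilon_0>0$.

Call $i$ \emph{erasable} if $c_0\theta\kappa_i^X\kappa_i^Y\le2\epsilon_0^2$. In that case $\theta\kappa_i^X\kappa_i^YC'_{Z_i}/(2\epsilon_0^2)$ lies in $\cK$. Represent it by $(\mu_i^X,\mu_i^Y)$, independently over $i$, and include in $a^X$ and $a^Y$ the terms
\[
\epsilon_0\varphi^X_i\mu^X_i/\kappa^X_i\qquad\text{and}\qquad\epsilon_0\varphi^Y_i\mu^Y_i/\kappa^Y_i .
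\]
Then $2\E[a^X\otimes a^Y]=\theta C'$ at $Z_i$. So observation $i$ has the same law under both mixtures in \eqref{eq:prior}, and contributes nothing to $\sigma_n^2$. Together these terms add at most $2\varpi\epsilon_0$ to each H\"older seminorm. By \eqref{eq:supp} they are uniformly $o(1)$.

\subsection{The least favorable prior on a good pair}

Let $d>2\bar s$. We describe the construction for $X$ and drop the superscript, writing $s=s_X$ and $L=L_X$. The construction for $Y$ is identical. The seminorm of a vector-valued function is the largest seminorm of the mass that it gives to a set of cells.

\paragraph{Step 1: flattening.} Let $\mathsf T_k$ be the Taylor polynomial of $q$ of degree $r$ at $z_k$. Let $\chi$ be a fixed smooth step function of $\log(|z-z_k|/(\ell\log n))/\log\log n$, equal to $0$ for $|z-z_k|\le\ell\log n$ and to $1$ for $|z-z_k|\ge\ell\log^2n$. Its $j$th derivative is $O(|z-z_k|^{-j}/\log\log n)$. Near $z_k$, replace $q$ by $\tilde q=\mathsf T_k+\chi\,(q-\mathsf T_k)$. By Lemma~\ref{lem:cut} with $\varrho=|z-z_k|$, this function has seminorm at most $(1-\gamma)L+o(1)$. Its $r$th derivative is constant within $\ell\log n$ of $z_k$.

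\paragraph{Step 2: perturbing the pair.} Define
\[
\underline e_s(w,\xi)=\max\{f(w):\ |f|_s\le1,\ f=0\text{ on }\{0\}\cup\xi\text{ and outside }\B_M\}.
\]
Rescale a maximizer at $(\tau w_k,\xi_k)$. This gives a function $f_k$ with seminorm at most $(1-\gamma)L$, supported within $M\ell$ of $z_k$, that vanishes at every design point except $Z_j$. There it equals
\[
e_k=(1-\gamma)L\,\ell^s\,\underline e_s(\tau w_k,\xi_k)=O(\ell^s\tau^{s\wedge1}).
\]
Let $\chi_k$ be a smooth bump of radius $\ell/\log n$ that equals one at both points of the pair. It vanishes at the other design points. Put $\rho=\frac12\sqrt{c_0}\,\ell^s\tau^{s\wedge1}$. Since $\tau$ is a negative power of $n$, both $e_k\chi_k$ and $\rho\chi_k$ have seminorm $o(1)$.

Let $u'_k=e^X_ke^Y_k/\theta$, and let $\Gamma_k$ attain \eqref{eq:dual} at $(z_k,u_k')$. Represent $\Gamma_k$ by $(\mu^X,\mu^Y)$. Independently, represent $C'_{z_k}/c_0$ by $(\tilde\mu^X,\tilde\mu^Y)$. Include in $a$ the term
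\[
\big(f_k-\tfrac12e_k\chi_k\big)\mu+\rho\,\chi_k\,\tilde\mu ,
\]
using independent copies for different pairs. Its values at the two points of the pair are $\rho\tilde\mu\mp\frac12e_k\mu$. By \eqref{eq:tau}, $\rho^X\rho^Y=c_0\theta/4$. Hence for $l,l'\in B_k$,
\begin{equation}\label{eq:mom}
\E\big[a^X(Z_l)\otimes a^Y(Z_{l'})\big]=\frac\theta4\big(C'_{z_k}\pm u'_k\Gamma_k\big),\qquad\text{with }+\text{ if and only if }l=l'.
\end{equation}

\paragraph{Step 3: the H\"older bounds hold.} First consider one pair, and two points $z,z'$ in the definition of the seminorm. If both lie in the flat region, only the perturbation contributes. If neither lies in the support of the perturbation, only $\tilde q$ contributes. Otherwise $|z-z'|\ge\ell(\log n-M)$, and by \eqref{eq:supp} the perturbation contributes $o(1)$. So the seminorm is at most $(1-\gamma)L+o(1)$.

The modifications of $q$ for different pairs have bounded seminorms and are supported in balls of radius $\ell\log^2n$, whose centers are at least $\ell\log^3n$ apart. By \eqref{eq:supp} again, making all of them at once adds only $o(1)$.

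Finally, erase every erasable point outside the good pairs, using the functions of Lemma~\ref{lem:card} and $2\varpi\epsilon_0=\gamma\min(L_X,L_Y)/2$. The total seminorm is at most $(1-\gamma/2)L+o(1)$, as required. Each random term vanishes at all design points outside its own block, so the mixtures factor over blocks.

\paragraph{Step 4: the information in a pair.} Expand the product of \eqref{eq:prior} over the two points, and subtract the null mixture from the alternative mixture.

Among the terms without $C'$, those of even degree in $a^Y$ cancel. Those of odd total degree in $(a^X,a^Y)$ have mean zero, by sign symmetry. What remains is $-2$ times the four terms \eqref{eq:mom}. The terms with $C'$ give $\theta C'_{z_k}$ in the coordinates $(X_l,Y_l)$ for each $l\in B_k$, up to $o(\theta)$.

Thus, up to $o(\theta)$, the difference of the mixtures is a sum of four terms. Each is $\pm\frac\theta2(C'_{z_k}-u'_k\Gamma_k)$ in the coordinates $(X_l,Y_{l'})$, tensored with $q^X_{z_k}\otimes q^Y_{z_k}$ in the other two. The sign is $+$ if and only if $l=l'$, which is the pattern of a swap statistic.

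The null mixture is $1+o(1)$ times $(q^X_{z_k}\otimes q^Y_{z_k})^{\otimes2}$. The four terms are orthogonal in the $\chi^2$ inner product of that law, because $C'_{z_k}-u'_k\Gamma_k$ has zero marginals. By \eqref{eq:dual}, the pair contributes $\theta^2(\Delta'_{z_k}(u'_k)+o(1))$ to $\sigma_n^2$, uniformly in $k$.

\subsection{Completing the proof of Theorem~\ref{thm:main}}

Let $R$ be the number of points that are neither erased nor in a good pair. Then
\[
\sigma_n^2\le\theta^2\sum_k\Delta'_{z_k}(u'_k)+c\,\theta^2R+o_P(1),
\]
where $c$ does not depend on $\Lambda$ or $M$. A point counted by $R$ either belongs to a close pair that is not good, or is not erasable and has no neighbor within $\Lambda\tau\ell$. By Lemmas~\ref{lem:card} and~\ref{lem:lln} and \eqref{eq:tau}, $\theta^2\E R\le c'\Lambda^{-\nu}+o(1)$. So for large $\Lambda$ the second term is small with high probability.

For the first term, apply Lemma~\ref{lem:lln}, the second inequality of Lemma~\ref{lem:rec}, and the reverse Fatou lemma. These apply because $\Delta'_z$ is bounded, continuous and nonincreasing. By \eqref{eq:comp} and \eqref{eq:scale}, as $n\to\infty$ and then $M\to\infty$, this term is asymptotically at most $(1-\gamma)^{-2-2d/\beta}\SNR_\star^2$. Since $\gamma$ is arbitrarily small, \eqref{eq:NP} gives (a).

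It remains to show that $0<\SNR_\star<\infty$. Positivity holds because $\cE<\infty$ almost surely and $\Delta_z(u)\uparrow\|h_z\|_z^2$ as $u\downarrow0$. The double integral in \eqref{eq:star} is finite, so we only need $\E[\cE^{-d/\beta}]<\infty$.

Take binary variables, uniform $P^0$ and a nonzero constant direction. Then $q$ is uniform and $C'=C$, so we may use $\gamma=1/2$ for every $\eta$. With $\Lambda$ and $M$ fixed, $\sigma_n$ is bounded in probability and does not depend on $\eta$. By \eqref{eq:NP}, with probability at least $1/2$, the power of every valid test is below a fixed constant less than one. If $\E[\cE^{-d/\beta}]$ were infinite, Appendix~\ref{app:ach} would give valid tests with power arbitrarily close to one, a contradiction. \qed

\subsection{Proof of the upper bounds in Theorem~\ref{thm:crit}}

We use only the erasure of Appendix~\ref{app:erase}. By hypothesis, the slack in the H\"older bounds does not shrink with $\gamma$, so $\epsilon_0$ can be chosen independently of $\gamma$.

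(i) Here $\theta=\ell^{\bar s}$. For each point with no neighbor within $2M\ell$, let $\varphi^X_i=\varphi_i^Y$ be a bump of radius $M\ell$. The supports are disjoint, and $\theta\kappa_i^X\kappa_i^Y=cM^{-\bar s}$. So these points are all erasable for some $M$ that does not depend on $\gamma$. Given $Z_i$, point $i$ is erased with probability at least $\pi_0-o(1)$, where $\pi_0=\exp(-\|g\|_\infty\mathrm{vol}(\B_{2M}))$.

The average $n^{-1}\sum_i\Delta'_{Z_i}(0)\mathbf 1\{i\text{ not erased}\}$ changes by $O(1/n)$ when one point moves, so it concentrates. Hence $\sigma_n^2\le(1-\pi_0)(1-\gamma)^{-2}\SNR^2_{\rm ORC}+o_P(1)$. Let $\gamma\to0$.

(ii) Every point that is erasable for $\theta_n$ is erasable for $\theta_n'$. By Lemmas~\ref{lem:card} and~\ref{lem:lln} with $\Lambda=1$, only $O_P(\theta_n^{-2})$ points remain. So $\sigma_n^2=O_P(\theta_n'^2/\theta_n^2)\to0$.

For the last claim, let $q^X,q^Y$ be the marginals of $P^0$, and leave the alternative unperturbed. Halve the erasability threshold and double the matrix represented by $(\mu_i^X,\mu_i^Y)$. Erased observations again have the same law under both hypotheses, and the rest is unchanged. \qed

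\subsection{Proof of Corollary~\ref{cor:bin}}

Take $P^0$ uniform and $C_z=t(\delta_1-\delta_0)^{\otimes2}$. Then $\Delta_z(u)=16(t-u)_+^2$, and \eqref{eq:star} equals $S^2$. The alternatives in \eqref{eq:prior} have covariance exactly $t\theta$. This proves the upper bound.

For the lower bound, let $a_k=(t-L^2|w_k|^2)_+$, so that $\psi_k=a_kxy$. Let $c_k\ge t\theta$ be the average conditional covariance over pair $k$. By \eqref{eq:bias} and Lemma~\ref{lem:lln},
\[
\theta\Big(\E T-\sum_kb_k\Big)\ge U':=\theta\sum_ka_k\big(c_k-\theta L^2|w_k|^2\big)\ge\theta^2\sum_ka_k^2\to S^2/16 .
\]
The rest of the margin is $o(1/\theta)$. The variance and the permutation variance of $\theta T$ are bounded.

Take any sequence of alternatives and pass to a subsequence. If $U'\to\infty$, the power tends to one by Chebyshev's inequality. If $U'$ is bounded, then $\theta^2\sum_ka_k^2c_k=O(\theta)$. The law of pair $k$ is within $O(c_k)+o(1)$ of an i.i.d.\ product law, so both variances equal
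\[
\theta^2\sum_ka_k^2\Var(X\mid z_k)\Var(Y\mid z_k)+o_P(1)\le S^2/256+o_P(1).
\]
If this tends to zero, the power tends to one. Otherwise the normal approximation in the proof of Lemma~\ref{lem:pow} applies, with signal-to-noise ratio at least $(S^2/16)/(S/16)=S$. \qed

\section{Technical lemmas}

\begin{lemma}[Cutoffs]\label{lem:cut}
Let $\varrho\ge0$ be a nondecreasing $1$-Lipschitz function of $|z|$, and let $\chi$ be a smooth function of $|z|$ with values in $[0,1]$. Suppose that $|f|_s\le1$, that $\|D^jf\|\le A\varrho^{s-j}$ for $0\le j\le r$, and that $\|D^j\chi\|\le\epsilon\varrho^{-j}$ for $1\le j\le r+1$, where $\epsilon\le1$. Then $|\chi f|_s\le1+c\,\epsilon^{s-r}$, with $c=c(A,s,d)$.
\end{lemma}

\begin{proof}
Put $a=s-r\in(0,1]$ and take $|z'|\le|z|$. Then
\[
|\chi(z)-\chi(z')|\le\min\{1,\epsilon|z-z'|/\varrho(z')\}\le(\epsilon|z-z'|/\varrho(z'))^a .
\]
Since $\|D^rf(z')\|\le A\varrho(z')^a$, the increment of $\chi D^rf$ is at most $(1+A\epsilon^a)|z-z'|^a$. By the Leibniz rule, $F=D^r(\chi f)-\chi D^rf$ satisfies $\|F\|\le c\epsilon\varrho^a$ and $\|DF\|\le c\epsilon\varrho^{a-1}$. Use the second bound if $|z-z'|\le\varrho(z)/2$, and the first otherwise. In both cases the increment of $F$ is at most $c\epsilon|z-z'|^a$.
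\end{proof}

\begin{lemma}[Recovery from a Poisson process]\label{lem:rec}
Let $\cN$ be a homogeneous Poisson process of positive intensity and $\mathbf u$ a unit vector. Almost surely $0<\cE_s(\mathbf u,\cN)<\infty$, and
\[
\limsup_{M\to\infty}\limsup_{t\downarrow0}\frac{\overline e_s(t\mathbf u,\cN\cap\B_M)}{t^{s\wedge1}}\le\cE_s(\mathbf u,\cN)\le\liminf_{M\to\infty}\liminf_{t\downarrow0}\frac{\underline e_s(t\mathbf u,\cN\cap\B_M)}{t^{s\wedge1}} .
\]
\end{lemma}

\begin{proof}
For $s\le1$ the first inequality holds by definition. For the second, use $f(z)=(t^s-|z-t\mathbf u|^s)_+$. Now let $s>1$. Positivity follows by taking $f$ supported near the origin.

\emph{Functions with many zeros are small.} This is a standard norming-set argument \cite{Wend}. Suppose $|f|_s\le1$, and every point within $\varrho$ of $z$ is within $c_\star\varrho$ of a zero of $f$. The Taylor polynomial $\mathsf T$ of $f$ at $z$ is at most $(2\varrho)^s$ in absolute value at these zeros. For a small constant $c_\star$, equivalence of norms on polynomials gives $\sup|\mathsf T|\le(2\varrho)^s+\frac12\sup|\mathsf T|$ on the ball of radius $\varrho$ around $z$. Hence
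\begin{equation}\label{eq:zeros}
\|D^jf(z)\|\le A\varrho^{s-j},\qquad0\le j\le r .
\end{equation}
By Borel--Cantelli, $\operatorname{dist}(y,\cN)-|y|^{1/4}$ is almost surely bounded above. So there is a random $\varrho_0\ge1$ such that the zeros condition holds for $\cN$ at every $z$, with $\varrho(z)=(\varrho_0^2+|z|)^{1/2}$.

\emph{First inequality.} Let $\cE^{(M_0)}=\cE_s(\mathbf u,\cN\cap\B_{M_0})$. For $M_0\ge2\varrho_0$, \eqref{eq:zeros} holds at $z=0$ for the functions in this supremum. By Arzel\`a--Ascoli, $\cE^{(M_0)}\downarrow\cE_s(\mathbf u,\cN)<\infty$.

Fix such an $M_0$ and $1\le j\le r$. On the functions that vanish on $\{0\}\cup(\cN\cap\B_{M_0})$, the functional $\partial^j_{\mathbf u}f(0)$ is bounded by $c_j|f|_s$, with $c_1=\cE^{(M_0)}$. By Hahn--Banach there is a measure $\lambda_j$ on this finite set with $|\partial_{\mathbf u}^jf(0)-\lambda_j(f)|\le c_j|f|_s$ for all $f$. Put $\hat\lambda=\sum_jt^j\lambda_j/j!$. Taylor's theorem gives
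\[
|\delta_{t\mathbf u}-\delta_0-\hat\lambda|^*_s\le t\,\cE^{(M_0)}+O(t^{s\wedge2}).
\]
For large $M$ and $t\le1$ we have $\|\hat\lambda\|_1\le Mt$, so $\hat\lambda$ is admissible. Let $M_0\to\infty$.

\emph{Second inequality.} Let $f$ be admissible for $\cE_s(\mathbf u,\cN)$. Let $\chi$ be a fixed radial bump that equals one near the origin, dilated to be supported in $\B_M$. By \eqref{eq:zeros}, Lemma~\ref{lem:cut} applies with $\epsilon=O(M^{-1/2})$. So $|\chi f|_s\le1+o(1)$ as $M\to\infty$. After normalization, $\chi f$ is admissible for $\underline e_s$, and $(\chi f)(t\mathbf u)/t\to\partial_{\mathbf u}f(0)$.
\end{proof}

The next lemma shows that, to leading order, only a close neighbor can prevent erasure. Its first interpolant, a product of linear factors, is also used in \cite{AL}. On its own that interpolant loses logarithmic factors.

\begin{lemma}[Interpolating bumps]\label{lem:card}
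Let $d>2\bar s$. There are functions $\varphi_i^X,\varphi_i^Y$ as in Appendix~\ref{app:erase}, with $\varpi$ depending only on $d,s_X,s_Y$, and there is $\nu>0$, such that the following holds. For every $c_1>0$ there is $c$ such that, for all $\Lambda\ge1$ and large $n$,
\[
\mathbb P\Big(\theta\kappa_i^X\kappa_i^Y>c_1,\ \min_{j\ne i}|Z_j-Z_i|>\Lambda\tau\ell\Big)\le c\,\Lambda^{-\nu}\tau^d .
\]
\end{lemma}

\begin{proof}
Move $Z_i$ to the origin and measure lengths in units of $\ell$. Let $y_1,y_2,\dots$ be the other points, at distances $t_1<t_2<\cdots$. Put $J=\lceil s_X\vee s_Y\rceil\le d$ and $\varrho=t_{J+1}\wedge1$. Let $n_0\le J$ be the number of points with $t_j<\varrho$.

Our functions will be supported in the open ball of radius $\varrho$. These balls have bounded overlap, by Stone's argument \cite{Stone}. Indeed, cover $\R^d$ by finitely many cones with apex $z$ in which all angles are at most $\pi/3$. Among the centers in one cone whose balls contain $z$, the ball of the farthest contains all the others. So there are at most $J+1$ of them.

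Let $\zeta$ be a smooth bump supported in the open unit ball, with $\zeta(0)=1$. If $n_0=0$, take $\varphi=\zeta$. Then $\theta\kappa_i^X\kappa_i^Y=O(\tau^\beta)<c_1$ for large $n$. So assume $n_0\ge1$. For $s\le1$, take $\varphi=\zeta(\cdot/t_1)$, which has seminorm $ct_1^{-s}$.

For $s>1$, take $\varphi=\zeta(\cdot/\varrho)\,\mathsf P$, where $\mathsf P$ is a polynomial with $\mathsf P(0)=1$ that vanishes at $y_1,\dots,y_{n_0}$. Its seminorm is at most $c\varrho^{-s}\sup_{\B_\varrho}|\mathsf P|$. We use the better of two choices.
\begin{itemize}
\item The product $\prod_{j\le n_0}(1-\langle z,y_j\rangle/t_j^2)$ gives at most $c\varrho^{n_0-s}\prod_{j\le n_0}t_j^{-1}\le c\prod_{j\le n_0}t_j^{-1}$. The last step holds because either $\varrho=1$ or $n_0=J\ge s$.
\item Let $\varsigma\le1$ be the smallest singular value of the $d\times n_0$ matrix of directions $y_j/t_j$. The affine interpolant with the smallest gradient has gradient at most $c/(\varsigma t_1)$. It gives at most $c\varrho^{-J}/(\varsigma t_1)$.
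\end{itemize}
Define
\[
\Xi=\min\Big\{\prod_{j=2}^{n_0}t_j^{-1},\ \varrho^{-J}\varsigma^{-1}\Big\}\ge1 .
\]
In all cases the seminorm is at most $c(\Xi/t_1)^{s\wedge1}$. By \eqref{eq:tau}, $\theta\kappa_i^X\kappa_i^Y\le c(\tau\Xi/t_1)^\beta$. So the event in the lemma implies $\Lambda\tau<t_1\le c_2\tau\Xi$, and by Markov's inequality its probability is at most
\[
(c_2\tau)^{d+\nu}\,\E\Big[\mathbf 1\{\Lambda\tau<t_1<1\}\;t_1^{-d-\nu}\,\Xi^{d+\nu}\Big].
\]
Take $\nu=1/(4J)$. Use the first bound on $\Xi$ to the power $d-\nu$, and the second to the power $2\nu$:
\[
\Xi^{d+\nu}\le\varrho^{-1/2}\,\varsigma^{-2\nu}\prod_{j=2}^{n_0}t_j^{-(d-\nu)} .
\]
In our units, the joint density of the first $j\le J+1$ neighbors is at most $\|g\|_\infty^j$. Integrate in polar coordinates. The radial integrals over $t_2,\dots,t_{n_0}$, and over $t_{J+1}$ when $\varrho<1$, are finite.

The angular integral is finite too. If $n_0=1$ then $\varsigma=1$. Otherwise $\varsigma$ is at least $n_0^{-1/2}$ times the least distance from one direction to the span of the others. That span lies in a hyperplane, since $n_0\le d$. The distance from a uniform direction to a hyperplane has finite negative moments of every order below one.

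The integral over $t_1$ is at most $(\Lambda\tau)^{-\nu}/\nu$, which gives the result.
\end{proof}

\begin{lemma}[Sums over good pairs]\label{lem:lln}
Let $d>2\bar s$ and fix $\Lambda,M$. The expected number of close pairs is $O(\theta^{-2})$, and the expected number that are not good is $o(\theta^{-2})$. For uniformly bounded measurable functions $F_n$,
\[
\theta^2\sum_kF_n(z_k,w_k,\xi_k)=\frac12\int g(z)^2\int_{\B_\Lambda}\E F_n\big(z,w,\cN_{g(z)}\cap\B_M\big)\,dw\,dz+o_P(1).
\]
\end{lemma}

\begin{proof}
The expected number of close pairs is $O(n^2(\tau\ell)^d)=O(\theta^{-2})$, by \eqref{eq:tau}. Given that a pair is close, it fails to be good with probability $O(\log^{-d}n+\tau^d\log^{3d}n)=o(1)$. We may therefore sum over all close pairs.

The mean of that sum, multiplied by $\theta^2$, is
\[
\frac{n-1}{2n}\iint_{|w|\le\Lambda}g(z)\,g(z+\tau\ell w)\,\E F_n(z,w,\xi_{n,z})\,dw\,dz ,
\]
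where $\xi_{n,z}$ is the rescaled configuration of the other $n-2$ points in $\B_M$. Translation is continuous in $L^1$, so $g(z+\tau\ell w)$ may be replaced by $g(z)$. At each Lebesgue point of $g$, $\xi_{n,z}$ converges in total variation to $\cN_{g(z)}\cap\B_M$. This gives the stated mean.

For the variance, let $R_l$ be the number of close pairs with a member within $M\ell$ of $Z_l$. Resampling $Z_l$ changes the sum by at most a constant times the old plus the new value of $R_l$. We have $\E R_l=O(\tau^d)$. Moreover $R_l$ is at most the square of the number of points within $(M+1)\ell$ of $Z_l$, and this number has bounded moments given any two other points. Hence $\E R_l^2=O(\tau^d)$. By the Efron--Stein inequality, the variance of the normalized sum is $O(\theta^4n\tau^d)=O(\theta^2)$.
\end{proof}

\end{document}
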